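\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\SPn}[2]{\langle \,#1\,|\,#2\, \rangle}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\Re}{\mathrm{Re}\,}
\newcommand{\sn}{\mathsf n}
\newcommand{\spp}{\mathsf p}
\newcommand{\scc}{\mathsf c}

\begin{document}

\title{Incoherent relaxation of the Ohmic Spin-Boson Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in the scaling limit of the Ohmic spin-boson model the spin polarization is a completely monotone function of time and tends to zero. This holds for all couplings $1/2\le\alpha<1$, all tunneling amplitudes and all temperatures, including zero. It confirms the incoherent relaxation conjectured by Leggett et al. The threshold $1/2$ is sharp.
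\end{abstract}

\maketitle

\section{Introduction and main result}

Let $\mathcal F$ be the bosonic Fock space over $L^2(\RR^3,d^3k)$, with vacuum $\Omega$, field energy $H_R=d\Gamma(|k|)$ and field operators $\phi(h)=2^{-1/2}(a^*(h)+a(h))$. A spin coupled to this field is described on $\CC^2\otimes\mathcal F$ by
\begin{equation}\label{H}
H=-\tfrac12\Delta_0\sigma_x+\tfrac12\varepsilon\sigma_z+H_R+\tfrac12\sigma_z\otimes\phi(h).
\end{equation}
Here $\Delta_0$ is the tunneling amplitude and $\varepsilon$ is the bias. We take the \emph{Ohmic} form factor,
\begin{equation}\label{ohm}
\tfrac12\,\omega^2\int_{S^2}|h(\omega,\Sigma)|^2d\Sigma=2\alpha\,\omega\, e^{-a\omega},
\end{equation}
with coupling strength $\alpha>0$ and cutoff frequency $1/a$. The \emph{scaling limit} is
$$
a\to0,\qquad \Delta_0=\Delta\,a^{-\alpha},\qquad \Delta>0\ \text{ fixed},
$$
so that the renormalized tunneling frequency $\Delta^{1/(1-\alpha)}$ stays constant.

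Leggett et al.\ \cite{Leggett} hold the spin at $\sigma_z=\sigma\in\{\pm1\}$ for $t<0$, let the field reach equilibrium with it at inverse temperature $\beta\in(0,\infty]$, and release the spin at $t=0$. If the field is measured from its equilibrium position, then \eqref{H} becomes, up to a constant,
\begin{equation}\label{Hs}
H^\sigma=-\tfrac12\Delta a^{-\alpha}\sigma_x+\tfrac12\varepsilon\sigma_z+H_R+\tfrac12(\sigma_z-\sigma)\otimes\phi(h)+\tfrac{\alpha}{2a}(\sigma_z-\sigma)^2 .
\end{equation}
We denote by $P_a^\sigma(t)$ the average of $\sigma_z$ at time $t$ under the dynamics of $H^\sigma$, when the spin starts in the state $\sigma$ and the field in its free thermal state. For $\beta<\infty$ the dynamics is implemented in the Araki--Woods representation, as in \cite{KMS}.

The central question of \cite{Leggett} is whether $P^+_a(t)$ oscillates or relaxes incoherently when $\varepsilon=0$. Their answer at low temperature is that it shows damped oscillations for $\alpha<1/2$ and decays exponentially at $\alpha=1/2$. For $1/2<\alpha<1$ their approximation is not controlled, and incoherent relaxation remained a conjecture. It has since been supported by formal calculations near $\alpha=1/2$ \cite{EGW,Kennes}. A form factor argument \cite{LS} gives $P$ as a series of real exponentials for $\alpha>1/2$, without determining the signs of the coefficients. We know of no proof of monotonicity, or even of positivity, at any $\alpha\in(1/2,1)$.

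Rigorous work on the dynamics has mostly been perturbative. Return to equilibrium was proved for small coupling in \cite{JP,BFS}. K\"onenberg, Merkli and Song \cite{KMS} proved it for arbitrary coupling and small $\Delta_0$, and the relaxation in that regime is analyzed in \cite{KM}. These two papers require $\beta<\infty$ and an infrared regularity which excludes \eqref{ohm}. M{\o}ller \cite{Mo} has spectral results without a small parameter, which do not address the shape of $P$. Part (a) of our main result needs no small parameter either.

\begin{thm}\label{main}
Let $0<\alpha<1$, $\Delta>0$ and $0<\beta\le\infty$. For every $\varepsilon\in\RR$, the limits $P^\sigma(t)=\lim_{a\to0}P^\sigma_a(t)$ exist, uniformly on bounded time intervals. Write $P$ for $P^+$ at $\varepsilon=0$.

{\bf (a)} If $1/2\le\alpha<1$, then there is a probability measure $\mu$ on $(0,\infty)$ such that
\begin{equation}\label{CM}
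P(t)=\int e^{-\gamma t}\,d\mu(\gamma),\qquad t\ge0 .
\end{equation}
In particular, $P$ is positive, strictly decreasing and log-convex, and it tends to zero. For $\beta<\infty$, the support of $\mu$ has no accumulation point in $[0,\infty)$, so $P$ decays exponentially. Moreover, $P(t)$ is nondecreasing in $\beta$, and $P(t)\le C(\log t)^{-1/2}$ for $t\ge2$, with $C$ independent of $\beta$.

{\bf (b)} If $0<\alpha<1/2$, then $P$ is not convex, so \eqref{CM} fails. There is an $\alpha_0<1/2$ such that $P$ takes negative values if $\alpha_0<\alpha<1/2$ and $\beta=\infty$.
\end{thm}

The golden rule formula of \cite{Leggett}, which motivated \cite{KMS}, now follows with an error bound valid for all times.

\begin{cor}\label{cor}
Let $1/2\le\alpha<1$.

{\bf (a)} For all $\Delta>0$ and $\beta<\infty$,
$$
\sup_{t\ge0}\big|P(t)-e^{-t/\tau_{\rm rel}}\big|\le C_\alpha\,\Delta^2\beta^{2-2\alpha},\qquad
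\tau_{\rm rel}^{-1}=\frac{\sqrt\pi\,\Gamma(\alpha)}{2\,\Gamma(\alpha+\frac12)}\,\Delta^2\Big(\frac\pi\beta\Big)^{2\alpha-1}.
$$

{\bf (b)} For all $\varepsilon\in\RR$ and $\beta\le\infty$ we have $|P^+(t)-P^-(t)|\le 2P(t)$. Hence the biased spin forgets its initial state at least as fast as the unbiased one.
\end{cor}

{\em Remarks.\ } 1. For $\beta<\infty$, the relaxation rates in \eqref{CM} are eigenvalues of a \emph{self-adjoint} operator $G$ with compact resolvent, and $P(t)=\SPn{\psi}{e^{-tG}\psi}$.

2. The scaling limit is essential. For $a>0$ we have $P^+_a(t)=1-\frac12\Delta_0^2t^2+o(t^2)$, which is not convex.

3. Exponential decay at $\beta=\infty$ is predicted for all $\alpha<1$ \cite{LS}. We prove it only for $\alpha$ near $1/2$ (Section \ref{near}). Likewise, we prove the change of sign only for $\alpha$ near $1/2$, where it was predicted in \cite{EGW,Kennes}.

\bigskip

{\bf Outline of the strategy.\ } In Section \ref{gas} we recall the exact expansion of $P^\sigma_a$ as a Coulomb gas on the time axis \cite{Leggett}. If one formally sets $a=0$, then all phases combine into a factor $g^2=-\frac12\Delta^2\cos\pi\alpha$ for each pair of charges. Our starting point is that for $\alpha>1/2$, where $g$ is real, this is the \emph{imaginary time} expansion of a self-adjoint three-level spin-boson Hamiltonian. This would give \eqref{CM} by the spectral theorem. The relation resembles the fusion of two spin $1/2$ monodromy matrices into one of spin $1$ \cite{BLZ,FLS}, but we do not use integrability.

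The obstacle is that the formal integrals diverge precisely for $\alpha\ge1/2$, and more and more orders diverge as $\alpha\uparrow1$. In Section \ref{cutoff} we show that a class of such gases can be renormalized, with a convergent series, and that the limit does not depend on the regularization (Theorem \ref{ren}). We use a tree expansion with running couplings, in the tradition of \cite{Ga}. For other approaches to related ultraviolet problems see \cite{LRV,HLV}. We then show that the real time gas needs no counterterms (Proposition \ref{noct}). It therefore has the same limit as a three-level model with \emph{real} counterterms.

Theorem \ref{main} is proved in Section \ref{relax}. To obtain $P(t)\to0$, we bound the linear response of the spin from below in terms of $P$, using a ferromagnetic correlation inequality, and from above using unitarity.

\section{Coulomb gas representation}\label{gas}

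\subsection{Expansion in the tunneling amplitude}

Expand the evolution in powers of $\Delta$ on both sides of the density matrix. For $a>0$ the series converges absolutely. Each term belongs to a pair of spin paths $(\sigma(s),\sigma'(s))$, with flips at times $t_1<\dots<t_n$. Let $\xi=(\sigma-\sigma')/2\in\{0,\pm1\}$. Let $e_j=\pm1$ be the jump of $\xi$ at $t_j$, and put $\kappa_j=1$ or $\kappa_j=-1$ according as $\sigma$ or $\sigma'$ flips. The paths which contribute to $P^\sigma_a$ begin and end with $\xi=0$. Averaging the resulting product of Weyl operators gives the weight \cite[Section IV]{Leggett}
\begin{equation}\label{FV}
e^{-i\varepsilon\int\xi}\ \prod_j\frac{i\kappa_j\Delta}{2a^{\alpha}}\ \prod_{i<j}\Big(1+\frac{i\kappa_it_{ij}}a\Big)^{2\alpha e_ie_j}e^{e_ie_jk_{\beta,a}(t_{ij})},
\end{equation}
where $t_{ij}=t_j-t_i$ and
\begin{equation}\label{k}
\begin{split}
k_{\beta,a}(t)&=2\alpha\int_0^\infty e^{-a\omega}\big(\coth\tfrac{\beta\omega}2-1\big)(1-\cos\omega t)\frac{d\omega}\omega\\
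&=2\alpha\sum_{l\ge1}\log\Big(1+\frac{t^2}{(l\beta+a)^2}\Big).
\end{split}
\end{equation}
We have $k_{\infty,a}=0$ and $k_{\beta,0}(t)=2\alpha\log\frac{\sinh(\pi t/\beta)}{\pi t/\beta}$. Set
$$
\Phi_{\beta,a}=\exp\sum_{i<j}e_ie_jk_{\beta,a}(t_{ij}).
$$
Now $\sum_{i<j}e_ie_j=-n/2$ and $\sum_{j>i}e_j=-\xi_i$, where $\xi_i$ is the value of $\xi$ after the $i$-th flip. Hence \eqref{FV} equals
\begin{equation}\label{FV2}
e^{-i\varepsilon\int\xi}\,\Phi_{\beta,a}\ \prod_j\tfrac i2\kappa_j\Delta\, e^{-i\pi\alpha\kappa_je_j\xi_j}\ \prod_{i<j}(t_{ij}-i\kappa_ia)^{2\alpha e_ie_j}.
\end{equation}
The first product is a matrix element of a product of $4\times4$ matrices $A_{e,\kappa}$, which act on the spin density matrix $\rho$. We use the coordinates
$$
\sn=\rho_{++}+\rho_{--},\qquad \spp=\rho_{++}-\rho_{--},\qquad \scc_+=\rho_{+-},\qquad \scc_-=\rho_{-+}.
$$
The matrices $A_e=\sum_\kappa A_{e,\kappa}$ have the following amplitudes, for $\xi=\pm1$, and no others:
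\begin{equation}\label{amp}
\sn\to\scc_\xi:\ \tfrac\Delta2\sin\pi\alpha,\qquad
\spp\to\scc_\xi:\ -\tfrac{i\Delta}2\xi\cos\pi\alpha,\qquad
\scc_\xi\to\spp:\ -i\Delta\xi .
\end{equation}
A loop $\spp\to\scc_\xi\to\spp$ thus has the weight
\begin{equation}\label{g}
g^2=-\tfrac12\Delta^2\cos\pi\alpha .
\end{equation}

\subsection{A class of gases}

Fix $\delta$ with $\frac12(1-\alpha)<\delta<1-\alpha$ and $1/\delta\notin\mathbb N$, and let $M=\lfloor1/\delta\rfloor$. Let $\xi$ be a diagonal matrix with entries in $\{0,\pm1\}$. A \emph{gas} consists of the following data.
\begin{itemize}
\item A finite list of \emph{flips} $(A,e,\zeta)$, where $e=\pm1$, $\xi A=A(\xi+e)$, $|\zeta|=1$ and $\Re\zeta\ge0$. A flip has charge $e$ and order $1$.
\item \emph{Counterterms} $K_2,\dots,K_M$, which are matrices commuting with $\xi$. The counterterm $K_m$ has charge $0$ and order $m$.
\item A functional $\Phi$, described below.
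\end{itemize}
A \emph{word} is a sequence of $n$ flips and counterterms, called vertices, with matrices $A_1,\dots,A_n$. Its order and its charge are the sums of those of its vertices. It is \emph{neutral} if its charge is zero. We may assume that each sum of consecutive charges has modulus at most $2$, since otherwise $A_n\cdots A_1=0$.

Place the vertices at times $0<t_1<\dots<t_n<t$. We use as variables the \emph{gaps} $\tau_0=t_1$, $\tau_j=t_{j+1}-t_j$, $\tau_n=t-t_n$, and we set
$$
F_a=\prod_{i<j}(t_{ij}+a\zeta_i)^{2\alpha e_ie_j}.
$$
The functional $\Phi$ is a function of the gaps, the charges and the initial value of $\xi$. Define
\begin{align}
Z_m(t)&=\sum A_n\cdots A_1\int_{0<t_1<\dots<t_n<t}F_a\,\Phi\ dt_1\cdots dt_n,\label{Z}\\
w_m(r)&=\sum A_n\cdots A_1\int_{(0,r)^{n-1}}F_a\ d\tau_1\cdots d\tau_{n-1}\qquad(2\le m\le M).\label{w}
\end{align}
Both sums run over the neutral words of order $m$. Since $w_m(1)-K_m$ involves only counterterms of lower order, the matrices $w_m(1)$ can be prescribed freely, and they determine the $K_m$.

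For $0<\eta\le1/10$, let $D_\eta$ be the set of complex gaps $\tau+z$ with $\tau_j\ge0$ and
$$
\sum_{j\in I}|z_j|<\eta\Big(1+\sum_{j\in I}\tau_j\Big)\quad\text{for every interval $I$ of indices.}
$$
We call $\Phi$ \emph{admissible}, with constants $\eta,B,C_0$, if it has two properties.
\begin{itemize}
\item[(i)] $\Phi$ is unchanged if a neutral group of consecutive vertices, whose inner gaps vanish, is replaced by a single vertex of charge zero.
\item[(ii)] $\Phi$ is analytic on $\bigcup_{|\theta|\le\pi/4}e^{i\theta}D_\eta$, and $|\Phi(e^{i\theta}(\tau+z))|\le C_0^{n+1}e^{B\sum\tau_j}$ there.
\end{itemize}
Let $U=\{|z|<r_0\}\cup\{|\arg z|<\pi/3\}$ for some $r_0>0$. For small $\eta$, the following functionals and their products are admissible.

(E1) $\exp\sum_{i<j}e_ie_jk(t_{ij})$, where $k$ is analytic on $U$, $k(0)=0$ and $|k''(z)|\le C(1+|z|)^{-2}$. Indeed, the partial sums of the charges are bounded, and so is $\int|k''||dz|$ along the polygon through the complex times. Two summations by parts therefore bound the exponent by $C(1+\sum\tau_j)$. Comparing the sum in \eqref{k} with an integral shows that $k_{\beta,a}$ qualifies, uniformly in $0\le a\le1$ and $\beta\ge\beta_0>0$.

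(E2) $\exp(-\int_0^tf(\xi(s))ds)$, for any $f:\{0,\pm1\}\to\CC$. If $f\ge0$, one can take $B=\eta\max f$.

(E3) $\int_0^tf(t-s)\xi(s)ds$, where $f$ is bounded and analytic on $U$.

\medskip

We need an operator version of \eqref{Z}. On the Fock space over $\ell^2(\mathbb N)$ let $H_0=\sum_{\nu\ge1}\nu\, b_\nu^*b_\nu$, and write $b^*(u)=\sum u_\nu b^*_\nu$, $b(u)=\sum u_\nu b_\nu$. Let $f_\nu=\sqrt{2\alpha/\nu}\,e^{-\nu a/2}$ and
\begin{equation}\label{N}
\begin{gathered}
N=e^{b^*(u)}e^{-tH_0}e^{-b(v)},\\
u_\nu=f_\nu\sum_je_je^{-\nu(t-t_j)},\qquad v_\nu=f_\nu\sum_je_je^{-\nu t_j}.
\end{gathered}
\end{equation}
The operator $N$ has property (i), and its vacuum expectation is $1$. With $V_e=e^{eb^*(f)}e^{-eb(f)}$, normal ordering gives
\begin{equation}\label{wick}
e^{-\tau_nH_0}V_{e_n}\cdots V_{e_1}e^{-\tau_0H_0}=N\prod_{i<j}\big(1-e^{-t_{ij}-a}\big)^{2\alpha e_ie_j}.
\end{equation}
Summing now over all words of order $m$, we put
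\begin{equation}\label{R}
R_m(\lambda)=\sum A_n\cdots A_1\otimes\int_{(0,\infty)^{n+1}}e^{-\lambda t}F_a\,\Phi\,N\ d\tau .
\end{equation}
The Laplace transform of $Z_m$ is the vacuum expectation of the part of $R_m$ which commutes with $\xi$.

\begin{thm}\label{ren}
Consider gases with $0<a\le1$, with $\Phi$ admissible with constants $\eta,B,C_0$, and such that $C_0$ bounds the number of flips, their norms and the $\|w_m(1)\|$.

{\bf (a)} There are constants $\lambda_0$, depending only on $B$, and $C$, independent of $a$ and locally uniform in $\alpha$, such that for all $m\ge1$
\begin{align}
\|R_m(\lambda)\|&\le C^m|\lambda|^{-1-m\delta}&&\text{if }|\lambda|\ge\lambda_0,\ \Re\lambda\ge|\lambda|/4,\label{Rb}\\
\|Z_m(t)\|&\le C^m\varrho^{-m\delta}e^{\varrho t}&&\text{if }\varrho\ge\lambda_0,\ t\ge0.\label{Zb}
\end{align}

{\bf (b)} Suppose that the flip matrices, the $w_m(1)$ and $\Phi$ converge as $a\to0$. Then $R_m(\lambda)$ converges in norm, and $Z_m(t)$ and $\sum_mZ_m(t)$ converge uniformly on bounded intervals. The limits depend only on $\alpha$, on $\lim\Phi$, on the $\lim w_m(1)$, and on the limits of the sums $A_\pm$ of the flip matrices of charge $\pm1$. In particular, they do not depend on the $\zeta$'s.
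\end{thm}

The \emph{real time gas} has the flips $(A_{e,\kappa},e,-i\kappa)$ and no counterterms. By \eqref{FV2}, $P^\sigma_a(t)$ is the $\spp$-coordinate of $\sum_mZ_m(t)$ applied to the state with $\sn=1$, $\spp=\sigma$, $\scc_\pm=0$. Here $\Phi=e^{-i\varepsilon\int\xi}\Phi_{\beta,a}$.

\begin{prop}\label{noct}
For the real time gas, the limits $L_m=\lim_{a\to0}w_m(1)$ exist for $2\le m\le M$. Each $L_m$ is real and diagonal in the coordinates $\sn,\spp,\scc_\pm$. Its $\sn$-entry is zero and its two $\scc$-entries are equal.
\end{prop}

Theorem \ref{ren} and Proposition \ref{noct} imply that the limits $P^\sigma$ exist. They also allow us to compute $P^\sigma$ from the \emph{Euclidean gas}, which has the flips $(A_\pm,\pm1,1)$ given by \eqref{amp}, and counterterms fixed by $w_m(1)=L_m$.

By induction on $m$, these counterterms have the same structure as the $L_m$. Indeed, sums over words have the spin flip symmetry used in Section \ref{sym}, no vertex leads into $\sn$, and closed loops carry powers of the real number $g^2$. Let $K(\xi)\in\RR$ be the entry of $\sum_mK_m$ on $\spp$ (if $\xi=0$) or on $\scc_\xi$. The counterterm vertices sum up to an exponential. On the step functions $\xi:[0,t]\to\{0,\pm1\}$ with unit jumps and $\xi(0)=\xi(t)=0$, define the measure
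\begin{equation}\label{meas}
d\MM_{a,t}=g^n\,e^{\int_0^tK(\xi(s))ds}\prod_{i<j}(t_{ij}+a)^{2\alpha e_ie_j}\ dt_1\cdots dt_n .
\end{equation}
The $\spp\to\spp$ entry of the evolution then gives
\begin{equation}\label{rep}
\tfrac12\big(P^+(t)-P^-(t)\big)=\lim_{a\to0}\int e^{-i\varepsilon\int\xi}\,\Phi_{\beta,0}\ d\MM_{a,t}.
\end{equation}
For $\varepsilon=0$ the left side is $P(t)$. The number $n$ is even, so \emph{$\MM_{a,t}$ is a positive measure if $\alpha\ge1/2$}.

\section{Proofs: Removal of the cutoff}\label{cutoff}

Until the last step of Section \ref{pren} we use property (ii) only for $\theta=0$, and we allow $|\arg\zeta|\le3\pi/4$.

\subsection{Subtractions}

Fix $\lambda$ and put $r=1/|\lambda|\le1$. Add to a word two \emph{ends}, of order and charge zero, at the times $0$ and $t$. Split the resulting row at its largest gap, and repeat this in both parts. For almost all $\tau$ this defines a binary tree. Its nodes are the gaps, and its leaves are the vertices and the ends. There are at most $4^{n+1}$ such trees.

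A node or leaf $v$ determines a cluster of consecutive leaves, of order $m_v$ and charge $q_v$. Let $s_v$ be the minimum of $r$ and the gap at the parent of $v$. The gaps adjacent to the cluster are at least $s_v$. We call a node $v$ \emph{small} if $\tau_v<r$, $m_v\le M$ and its cluster contains no end. All nodes below a small node are small.

We have $F_a=\prod_vF_v$, where $F_v$ collects the pairs $i<j$ that are separated at the node $v$. Write the factor of such a pair as
$$
\exp\Big(2\alpha e_ie_j\big[\log(t_{ij}+a)+d_{\zeta_i}(t_{ij})\big]\Big),\qquad d_\zeta(z)=\log\frac{z+a\zeta}{z+a}.
$$
For each small neutral node $u$ we introduce a parameter $x_u$. It enters the external factor $e^{-\lambda t}\Phi N$ and the factors $F_v$ with $v$ strictly above $u$. In these factors, we multiply by $x_u$ all gaps inside the cluster of $u$, and also the functions $d_{\zeta_i}$ of all vertices $i$ in that cluster. Call the resulting integrand $I(\tau,x)$. At $x=1$ it is the integrand of \eqref{R}. At $x_u=0$, neutrality and property (i) show that the factors just named are those of a word in which the cluster is a single vertex of charge zero.

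Starting from the root, we write at each small neutral node
$$
I|_{x_u=1}=I|_{x_u=0}+\int_0^1\partial_{x_u}I\,dx_u .
$$
In the second term we continue with the nodes below $u$, and in the first term we do not. Sum the first terms over all neutral clusters of order $m_u$ with inner gaps less than $s_u$, and add the term in which $K_{m_u}$ stands in place of the cluster. By \eqref{w}, the result is a single vertex with matrix $w_{m_u}(s_u)$. Therefore
\begin{equation}\label{tree}
R_m(\lambda)=\sum_{\rm words}\ \sum_{\rm trees}\int d\tau\ \widetilde A_n\cdots\widetilde A_1\otimes\Big(\prod_u\int_0^1dx_u\,\partial_{x_u}\Big)I(\tau,x).
\end{equation}
Here $\tau$ ranges over the gaps which produce the given tree, and $u$ runs over the small neutral nodes. For a flip, $\widetilde A_j=A_j$. For a counterterm vertex, $\widetilde A_j=w_{m_j}(s_j)$.

The derivative $w_m'(\rho)$, $0<\rho\le1$, has the same expansion. In that case $r=1$, there are no ends and no external factor, the gap at the root equals $\rho$, and we do not subtract at the root. Only the $w_{m'}$ with $m'<m$ occur in it.

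\subsection{Bound on the integrand}

\begin{lem}\label{integrand}
For $n\ge1$ and $\lambda$ as in \eqref{Rb},
$$
\Big\|\prod_u\partial_{x_u}I\Big\|\le C^n\prod_{\tau_j>r}e^{-|\lambda|\tau_j/8}\prod_{v\ \rm small}\Big(\frac{\tau_v+a}{s_v+a}\Big)^{\alpha}\prod_{{\rm flips}\ j}(s_j+a)^{-\alpha}.
$$
The same bound holds in the expansion of $w_m'$, with the root omitted from the second product.
\end{lem}

\begin{proof}
Fix $x_u^0\in[0,1]$, and let the $x_u$ vary in the complex discs
$$
|x_u-x_u^0|\le\chi\,\frac{s_u+a}{\tau_u+a},
$$
where $\chi$ is a small constant. A \emph{block} is a maximal small cluster, or a vertex which lies in no small cluster. Let $s$ and $q$ be its values of $s_v$ and $q_v$. A block has at most $M$ vertices, and the gaps between blocks are not scaled.

The ratios $(s_u+a)/(\tau_u+a)$ telescope along a branch of the tree. Hence a gap $\tau_j$ inside a block moves away from its value at $x^0$ by at most
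$$
C\chi\,\tau_j\,\frac{s+a}{\tau_j+a}\le C\chi s .
$$
Similarly, the product $y_i$ of the parameters which multiply $d_{\zeta_i}$ satisfies $|y_i|\le C(s+a)/a$. In a factor $F_v$ with $v$ small, the same bounds hold with $\tau_v$ in place of $s$.

Since $s$ is at most either gap adjacent to the block, the scaled gaps lie in $D_\eta$ when $\chi$ is small. For the same reason, each $t_{ij}$ in a factor $F_v$ differs from its value at $x^0$ by a relative error $O(\chi)$. It therefore lies in a narrow sector around the positive axis, in which
\begin{equation}\label{d}
|d_\zeta(z)|\le \frac{Ca}{|z|+a},\qquad |d'_\zeta(z)|\le \frac{Ca}{(|z|+a)^2}.
\end{equation}
We split $I$ into four factors.

{\em 1. Pairs within a block.} Let $v$ be small, with children of charges $q'$ and $q''$. In $F_v$, each $|t_{ij}+a|$ is comparable to $\tau_v+a$, and $y_id_{\zeta_i}(t_{ij})$ is bounded. Thus
\begin{equation}\label{Fv}
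|F_v|\le C(\tau_v+a)^{2\alpha q'q''}=C(\tau_v+a)^{\alpha(q_v^2-q'^2-q''^2)}.
\end{equation}

{\em 2. The terms $d_\zeta$ between different blocks.} Fix a vertex $i$ in a block of scale $s$. Summation by parts along the polygon through the later blocks, together with \eqref{d}, gives
$$
\Big|\sum_je_jd_{\zeta_i}(t_{ij})\Big|\le \frac{Ca}{s+a}.
$$
This compensates for $y_i$. These terms therefore contribute at most $C^n$.

{\em 3. The terms $\log(t_{ij}+a)$ between different blocks, together with $N$.} Let $N_b$ be the operator \eqref{N} of the block $b$ alone, with no outer gaps. Normal ordering as in \eqref{wick} shows that our factor is the ordered product of the $N_b$ and of the $e^{-\tau_jH_0}$ for the gaps outside the blocks, times
$$
\prod\Big(\frac{t_{ij}+a}{1-e^{-t_{ij}-a}}\Big)^{2\alpha e_ie_j}.
$$
The last product is over pairs in different blocks. Up to a factor bounded by $C^n$ it is of the form (E1). It is thus at most $C^ne^{B_*t^0}$, where $t^0$ is the total time at $x^0$ and $B_*$ is an absolute constant. We claim that
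\begin{equation}\label{block}
\|e^{-sH_0/2}N_b\,e^{-sH_0/2}\|\le C(s+a)^{-\alpha q^2}.
\end{equation}
For a single mode and $|z|<1$,
\begin{equation}\label{mode}
\|e^{ub^*}z^{b^*b}e^{-vb}\|=\exp\Big(\frac{|v|^2}2+\frac{|u-z\bar v|^2}{2(1-|z|^2)}\Big).
\end{equation}
To see this, note that the operator is a multiple of $Wz^{b^*b}W'$ for suitable Weyl operators $W,W'$. Its norm is therefore attained on normalized coherent states, and a Gaussian maximization gives \eqref{mode}.

For the mode $\nu$ in \eqref{block} we have $z=1+O(\nu s)$ and $|z|\le e^{-7\nu s/8}$, and both $u$ and $v$ are of the form
$$
\sqrt{2\alpha/\nu}\ e^{-\nu(s+a)/2}\big(q+O(\nu s\,e^{\nu s/8})\big).
$$
The second terms in the exponent of \eqref{mode} then have a bounded sum over $\nu$. The first terms add up to $-\alpha q^2\log(s+a)+O(1)$. This proves \eqref{block}. Each gap outside the blocks is long enough to supply the factors $e^{-sH_0/2}$ for both of its neighbours. Hence the third factor is at most $C^ne^{B_*t^0}\prod_b(s+a)^{-\alpha q^2}$.

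{\em 4. The factor $e^{-\lambda t}\Phi$.} Since $|\lambda||t-t^0|\le Cn$, it is at most $C^ne^{(B-\Re\lambda)t^0}$.

For $|\lambda|\ge8(B+B_*)$, the exponentials in steps 3 and 4 combine to at most $e^{-|\lambda|t^0/8}$. The powers in \eqref{Fv} and \eqref{block} combine to
$$
\prod_{v\ \rm small}\Big(\frac{\tau_v+a}{s_v+a}\Big)^{\alpha q_v^2}\prod_{{\rm flips}\ j}(s_j+a)^{-\alpha}.
$$
This contains the required factor for each charged small node. For each neutral one, Cauchy's estimate in $x_u$ gives a factor $C(\tau_u+a)/(s_u+a)$, which is better than required. For $w_m'$ only step 1 is needed, with $q_v=0$ at the root.
\end{proof}

\subsection{Proof of Theorem \ref{ren}}\label{pren}

{\em Power counting.} We show by induction on $m\le M$ that for $0<\rho\le1$
\begin{equation}\label{wb}
\|w_m'(\rho)\|\le C(\rho+a)^{m\delta-2},\qquad \|w_m(\rho)\|\le C(\rho+a)^{m\delta-1}.
\end{equation}
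The second bound follows from the first, since $w_m(1)$ is bounded and $m\delta<1$.

Assume \eqref{wb} for the orders which occur at the leaves. By Lemma \ref{integrand} and $\delta<1-\alpha$, each vertex $j$ contributes at most $C(s_j+a)^{m_j\delta-1}$. We integrate the gaps from the leaves towards the root. At a small node $v$ we get
$$
\int_0^{s_v}(\tau+a)^{m_v\delta-2}\Big(\frac{\tau+a}{s_v+a}\Big)^\alpha d\tau\le C(s_v+a)^{m_v\delta-1},
$$
because $m_v\ge2$ and $2\delta+\alpha>1$. So the bound for a vertex reproduces itself. Applying this to the two children of the root yields the first estimate in \eqref{wb}, and the induction is complete.

Now consider \eqref{tree}. Each block contributes at most $Cs^{m_v\delta-1}$. At a node with $\tau_v<r$, $m_v>M$ and no end, we have
$$
\int_0^{s_v}\tau^{m_v\delta-2}d\tau\le Cs_v^{m_v\delta-1},
$$
since $m_v\delta\ge(M+1)\delta>1$. In the same way, a cluster with inner gaps less than $r$ contributes $s_v^{m_v\delta}$ if it contains one end, and $r^{m\delta+1}$ if it contains both. Each gap larger than $r$ contributes at most $8r$. If there are $l\ge1$ such gaps, then they separate $l-1$ clusters without ends and two clusters with one end, and the total power of $r$ is again $m\delta+1$. There is one constant for each node, and there are at most $C^m$ words and trees. This proves \eqref{Rb}.

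{\em Convergence.} Repeat the estimates with a slightly larger exponent $\delta_1<1-\alpha$ which gives the same $M$. Both children of the smallest gap are leaves, and at least one of them is a vertex. Hence we gain a factor $(\min_j\tau_j+a)^{\delta_1-\delta}$. Consequently, in \eqref{tree} and in $w'_m(\rho)$,
\begin{equation}\label{slack}
\text{the region $\min_j\tau_j<\epsilon$ contributes }O\big((\epsilon+a)^{\delta_1-\delta}\big).
\end{equation}
On the complementary region, $I$ converges as $a\to0$ on a complex neighbourhood of the cube of the $x_u$, with an integrable bound. The limit does not involve $\zeta$, because $d_\zeta\to0$. By induction on $m$, dominated convergence shows that $w_m'(\rho)$ and $w_m(\rho)$ converge. It then shows that $R_m(\lambda)$ converges. Since the limiting integrand does not distinguish between flips of equal charge, the limits depend only on the data listed in (b).

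{\em The time domain.} For $a>0$, the functions $Z_m(t)$ and $w_m(\rho)$ are analytic in the sector of half-angle $\pi/4$. For $|\theta|\le\pi/4$, the function $Z_m(e^{i\theta}t)$ is the term \eqref{Z} of a rotated gas. That gas has the flips $(e^{i\theta(1-\alpha)}A,e,e^{-i\theta}\zeta)$, the counterterms $e^{i\theta}K_m$ and the functional $\Phi(e^{i\theta}\cdot)$. Its matrices \eqref{w} are $e^{i\theta}w_m(e^{i\theta}\rho)$.

These matrices are bounded at $\rho=1$, by induction on $m$. Indeed, the first bound in \eqref{wb} uses only lower orders and controls $w_m'(e^{i\theta})$, which we integrate along the unit circle. So \eqref{Rb} applies to the rotated gases.

Rotating the Laplace integral, we find that the transform of $Z_m$ is analytic and bounded by $C^m|\lambda|^{-1-m\delta}$ for $|\lambda|\ge\lambda_0$ and $|\arg\lambda|\le5\pi/8$. We double $\lambda_0$ and invert the transform along the rays $\arg\lambda=\pm3\pi/5$, joined by an arc of radius $\varrho$. This gives \eqref{Zb}. In case (b), the transforms converge on this contour by Vitali's theorem, so $Z_m(t)$ converges locally uniformly. Choosing $\varrho$ with $C\varrho^{-\delta}\le1/2$ controls the sum over $m$. \qed

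\subsection{Proof of Proposition \ref{noct}}\label{sym}

Let $W_m(a)$ be the matrix $w_m(1)$ of the real time gas with $\Delta=1$. For general $\Delta$, this matrix is $\Delta^mW_m(a)$.

{\em Structure.} The weights are invariant under $(\sigma,\sigma')\mapsto(-\sigma,-\sigma')$. Hence $W_m$ is diagonal in the coordinates $\sn,\spp,\scc_\pm$, with equal $\scc$-entries. The exchange $\sigma\leftrightarrow\sigma'$ turns the weights into their complex conjugates, so the entries are real. Finally, $F_a$ does not depend on $\zeta_n$. The last flip can thus be summed to $A_\pm$, and by \eqref{amp} the $\sn$-entry vanishes.

{\em Boundedness.} Suppose that $\max_m\|W_m(a)\|\to\infty$ along a sequence $a\to0$. Choose $\Delta(a)$ such that $\max_m\Delta(a)^m\|W_m(a)\|=1$. Then $\Delta(a)\to0$. Along a subsequence, $\Delta(a)^mW_m(a)\to L_m'$, and not all $L_m'$ vanish.

Fix $0<\theta\le1$. Let $S_a(t)=\sum_mZ_m(t)$ for the real time gas with tunneling amplitude $\theta\Delta(a)$ and $\Phi=1$. By Theorem \ref{ren}, $S_a$ has the same limit as the gas with no flips and with $w_m(1)=\theta^mL_m'$. The counterterms of that gas are $\theta^mK'_m$, where the $K_m'$ do not all vanish. Thus
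$$
S_a(t)\to\exp\Big(t\sum_m\theta^mK_m'\Big).
$$
We will show that $S_a(t)\to1$ for all $t$ and $\theta$, which is a contradiction.

Take $H^\sigma$ with $\varepsilon=0$ and with $\theta\Delta(a)$ in place of $\Delta$. Let $\psi_\sigma=\varphi_\sigma\otimes\Omega$, where $\sigma_z\varphi_\sigma=\sigma\varphi_\sigma$. The Dyson series of $\SPn{\psi_\sigma}{e^{-tH^\sigma}\psi_\sigma}$ is that of a gas with two states $\xi=0,1$, flip amplitudes $\theta\Delta(a)/2$, $\zeta=1$ and $\Phi=1$. Add counterterms such that $w_m(1)=0$. By symmetry they are real multiples of the identity. Call their sum $E$; it is the same for both $\sigma$. Since the flips tend to zero, Theorem \ref{ren} gives
$$
\SPn{\psi_\sigma}{e^{-t(H^\sigma-E)}\psi_\sigma}\to1\qquad\text{for all }t>0 .
$$
Taking $t=1$ and $t=2$, we see that the spectral measure of $H^\sigma-E$ in $\psi_\sigma$ concentrates at zero. Therefore
\begin{equation}\label{frozen}
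e^{-it(H^\sigma-E)}\psi_\sigma-\psi_\sigma\to0 .
\end{equation}
The block $\xi=0$ of $S_a(t)$ consists of the transition probabilities of the spin at $\beta=\infty$. By \eqref{frozen} it tends to the identity.

Let $u_\sigma\in\mathcal F$ be the $\varphi_\sigma$-component of $e^{-itH^\sigma}\psi_\sigma$. The Dyson series of $\SPn{u_-}{u_+}$ is given by \eqref{FV}, summed over the paths from $(+,-)$ to $(+,-)$. For these paths $\sum_{j>i}e_j=1-\xi_i$, so that \eqref{FV} and \eqref{FV2} differ by the factor $\exp(i\pi\alpha\sum_i\kappa_ie_i)$. This factor is $1$, because each of the two spin paths returns to its initial value. Hence the $\scc_+$-entry of $S_a(t)$ is $\SPn{u_-}{u_+}$, which tends to $1$ by \eqref{frozen}. The $\scc_-$-entry is the same. So $S_a(t)\to1$, and the $W_m$ are bounded.

{\em Convergence.} We show by induction on $m$ that $W_m(a)$ converges with an error $O(a^\epsilon)$ for some $\epsilon>0$. Homogeneity gives
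\begin{equation}\label{hom}
w_m(\rho)=\rho^{\,p}\,W_m(a/\rho),\qquad p=m(1-\alpha)-1 .
\end{equation}
In the tree expansion of $w_m'(1)$, consider the region where all gaps exceed $a^\theta$. There, the integrand differs from its limit by $O(a^{\epsilon-C\theta})$, by \eqref{d} and by \eqref{hom} for the lower orders. The rest is controlled by \eqref{slack}. Choosing $\theta$ small, we get a matrix $D$ and an $\epsilon'>0$ such that
$$
pW_m(a)-aW_m'(a)=w_m'(1)=D+O(a^{\epsilon'}).
$$
If $p\ne0$, the solutions are $D/p+D'a^p+O(a^{\epsilon''})$ with $\epsilon''>0$. If $p=0$, they are $-D\log a+D'+O(a^{\epsilon'})$. In both cases, a bounded solution converges at a power rate. \qed

\section{Proofs: Relaxation of the spin}\label{relax}

Rescaling time in \eqref{Hs} shows that for $l>0$
\begin{equation}\label{scale}
P(t;\Delta,\beta)=P(t/l;\,\Delta l^{1-\alpha},\,\beta/l).
\end{equation}
Since $L_m$ is proportional to $\Delta^m$, so are the limits of $Z_m$ and $R_m$.

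\subsection{A self-adjoint generator}\label{gen}

Let $1/2\le\alpha<1$, so that $g$ is real. By \eqref{k}, for a neutral path,
$$
\Phi_{\beta,0}=\exp\Big(-\alpha\int_0^\infty\big(\coth\tfrac{\beta\omega}2-1\big)\Big|\sum_je_je^{i\omega t_j}\Big|^2\frac{d\omega}\omega\Big).
$$
This is positive and nondecreasing in $\beta$. Since $\MM_{a,t}\ge0$, formula \eqref{rep} shows that $P(t)$ is nondecreasing in $\beta$. It also proves Corollary \ref{cor}(b).

Now let $\beta<\infty$. By \eqref{scale} we may take $\beta=2\pi$. On $\CC^3$ let $\xi={\rm diag}(1,0,-1)$, and let $S_\pm$ be the shifts of $\xi$ by $\pm1$, with unit matrix elements. The operator $W=(1-e^{-a})^\alpha V_1$ is a unitary Weyl operator, and $W^*=(1-e^{-a})^\alpha V_{-1}$. Hence
\begin{equation}\label{G}
G_a=H_0+\alpha\xi^2-K(\xi)-g\,a^{-\alpha}\big(S_+\otimes W+S_-\otimes W^*\big)
\end{equation}
is self-adjoint and has compact resolvent.

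Expand $(G_a+\lambda)^{-1}$ around $H_0+\alpha\xi^2$. By \eqref{wick}, we obtain $\sum_mR_m(\lambda)$ for the gas with flips $(gS_\pm,\pm1,1)$, with the counterterms of the Euclidean gas, and with
\begin{gather*}
\Phi=\Big(\frac{1-e^{-a}}a\Big)^{\alpha q^2}\exp\Big(-\alpha\int\xi^2+\sum_{i<j}e_ie_jk(t_{ij})\Big),\\
k(t)=2\alpha\log\frac{a\,(1-e^{-t-a})}{(t+a)(1-e^{-a})}.
\end{gather*}
Here $q$ is the charge of the word. This functional is admissible, uniformly in $a$. Closed loops have the same weights as in the Euclidean gas. So $w_m(1)$ is the restriction of $L_m$ to $\spp,\scc_\pm$, and Theorem \ref{ren} applies.

There is thus a $\lambda_1$, independent of $a$, such that the series converges and is analytic near $[\lambda_1,\infty)$. It continues the resolvent analytically, so $G_a\ge-\lambda_1$. For $\lambda>\lambda_1$, the resolvents converge in norm to positive compact operators $R(\lambda)$ which satisfy the resolvent identity. By \eqref{Rb},
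$$
\|R(\lambda)-(H_0+\alpha\xi^2+\lambda)^{-1}\|=O(\lambda^{-1-\delta}).
$$
Hence $\lambda R(\lambda)\to1$ strongly as $\lambda\to\infty$. It follows that $R(\lambda)=(G+\lambda)^{-1}$, where $G$ is self-adjoint, bounded below and has compact resolvent.

Let $\psi$ be the product of the state $\xi=0$ and the vacuum. On paths from $\xi=0$ to $\xi=0$ we have $\int\xi^2=-\sum_{i<j}e_ie_jt_{ij}$. Since $e^{t/2}(1-e^{-t})=2\sinh(t/2)$, the functional $\Phi$ tends to $\Phi_{2\pi,0}$ on these paths. By \eqref{rep} and Theorem \ref{ren}(b), $\SPn{\psi}{R(\lambda)\psi}$ is the Laplace transform of $P$. Therefore
\begin{equation}\label{PG}
P(t)=\SPn{\psi}{e^{-tG}\psi}.
\end{equation}
As $|P|\le1$, the spectral measure $\mu$ of $\psi$ is supported in $[0,\infty)$. Its support has no finite accumulation point.

Theorem \ref{ren}(b), applied along sequences with $a\to0$ and $\beta\to\infty$, shows that $P(t)$ converges to its zero temperature value as $\beta\to\infty$. The limit is continuous and equals $1$ at $t=0$. By the continuity theorem for Laplace transforms, \eqref{CM} holds at $\beta=\infty$ too, with a probability measure on $[0,\infty)$.

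To finish the proof of Theorem \ref{main}(a), it suffices to prove the logarithmic bound at $\beta=\infty$. By monotonicity it then holds for all $\beta$, and it implies $\mu(\{0\})=0$.

\subsection{Decay at zero temperature}

Let $\beta=\infty$ and $1/2<\alpha<1$. The case $\alpha=1/2$ is treated in Section \ref{near}. By \eqref{scale} we may take $\Delta$ as small as we like. Let $r_a(t,f)$ be the derivative at $\theta=0$ of $P_a^+(t)$ when the bias at time $s$ is $\theta f(t-s)$. For $Y\ge8$ we choose
$$
f_Y(x)=\frac x{x^2+1}-\frac x{x^2+Y^2}=\int_0^\infty(e^{-\omega}-e^{-Y\omega})\sin(\omega x)\,d\omega .
$$
We have $f_Y(x)\ge0$ for $x\ge0$, and $f_Y(x)\ge1/(4x)$ for $1\le x\le Y/2$.

{\em Upper bound.} Put
$$
\tilde h=e^{i\omega t}\,h\,\frac{e^{-\omega}-e^{-Y\omega}}{4\alpha\,\omega\, e^{-a\omega}}.
$$
By \eqref{ohm}, ${\rm Im}\SPn{e^{i\omega s}h}{\tilde h}=f_Y(t-s)$, and $\|\tilde h\|^2\le C\log Y$ for $a\le1$. Replacing the initial vacuum by $e^{i\theta\phi(\tilde h)}\Omega$ shifts the free field $\phi(e^{i\omega s}h)$ by $\theta f_Y(t-s)$, up to a fixed sign. This has the same effect on the spin as the bias. Since $\|\sigma_z\|=1$, we obtain
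\begin{equation}\label{up}
|r_a(t,f_Y)|\le2\|\phi(\tilde h)\Omega\|\le C\sqrt{\log Y}.
\end{equation}

{\em Lower bound.} The response is given by the real time gas with the functional $-i\int f(t-s)\xi(s)ds$, which is of type (E3). We compute its limit with the Euclidean gas. The $\spp\to\spp$ entry vanishes, by the symmetry $\xi\mapsto-\xi$. In the $\sn\to\spp$ entry, no counterterm acts before the first flip.

Let $\MM'_{a,s}$ be the measure \eqref{meas} on $[0,s]$, with $g^{n-2}$ in place of $g^n$ and with $t_1$ fixed at $0$. Put $O(s,x)=\int\xi(0_+)\xi(x)\,d\MM'_{a,s}$. Then \eqref{amp} gives
\begin{equation}\label{resp}
\begin{gathered}
-\lim_{a\to0}r_a(t,f)=\tfrac12\Delta^2\sin(\pi\alpha)\lim_{a\to0}J_a(t,f),\\
J_a(t,f)=\int_0^tds\int_0^sdx\,f(s-x)\,O(s,x).
\end{gathered}
\end{equation}
Fix the intervals $I_1,I_2,\dots$ on which $\xi\neq0$, and let $\xi^{(k)}=\pm1$ be the value of $\xi$ on $I_k$. The weight \eqref{meas} depends on these signs only through
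$$
\exp\sum_{k<l}\xi^{(k)}\xi^{(l)}\int_{I_k}\int_{I_l}\frac{2\alpha\,du\,du'}{(|u-u'|+a)^2}.
$$
This is an Ising ferromagnet. As in Griffiths' first inequality \cite{Gr}, the sum over the signs of this weight times $\xi(0_+)\xi(x)$ is a power series in the couplings with nonnegative coefficients. Thus $O\ge0$. Moreover, for $x<l$, we can only decrease $O(l+u,x)$ by restricting to paths with $\xi(l)=0$ and deleting the couplings across $l$. Hence
$$
O(l+u,x)\ge O(l,x)\,Q_a(u),
$$
where $Q_a(u)$ is the total mass of $\MM_{a,u}$. By \eqref{rep}, $Q_a\to P$ locally uniformly.

We insert this inequality into \eqref{resp} with $t=Y/2$, and average over $l\in(0,1)$. The result is
\begin{equation}\label{low}
J_a(Y/2,f_Y)\ge J_a(1,1)\int_1^{Y/2-1}\frac{Q_a(u)}{4(u+1)}\,du .
\end{equation}
By Theorem \ref{ren}, $\lim_{a\to0} J_a(1,1)$ is a convergent power series in $\Delta$. Its constant term is $2\int_0^1(1-\tau)\tau^{1-2\alpha}d\tau$. It is therefore positive for small $\Delta$.

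We already know that $P$ is nonincreasing. Combining \eqref{up}, \eqref{resp} and \eqref{low} gives
$$
P(Y/2)\log(Y/4)\le C\sqrt{\log Y}.
$$
This proves Theorem \ref{main}(a) for $\alpha>1/2$.

\subsection{Couplings near and below $1/2$}\label{near}

Let $\alpha<1/2$. We may take $\delta>1/2$, and then there are no counterterms. The odd orders vanish, and \eqref{Zb} with $\varrho=1/t$ shows that the orders $m\ge4$ contribute $o(t^2)$ as $t\to0$. By \eqref{rep},
$$
P(t)=1-\frac{\Delta^2\cos\pi\alpha}{(1-2\alpha)(2-2\alpha)}\,t^{2-2\alpha}+o(t^{2-2\alpha}).
$$
So $P'(0_+)=0$, while $P(t)<P(0)$ for small $t>0$. Hence $P$ is not convex.

Next let $|\alpha-\frac12|\le\frac1{20}$ and $\delta=2/5$, so that $M=2$. The $\spp$-entry of $w_2(1)$ in the real time gas is $-\Delta^2\,\Re\int_0^1(a+i\tau)^{-2\alpha}d\tau$, and each $\scc$-entry is half of this. On $\spp,\scc_\pm$ we therefore have
$$
L_2=-\gamma_*(2-\xi^2),\qquad \gamma_*=\frac{\Delta^2\cos\pi\alpha}{2(1-2\alpha)},\qquad g^2=-\gamma_*(1-2\alpha).
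$$
At $\alpha=1/2$ we have $\gamma_*=\pi\Delta^2/4$ and $g=0$. Then \eqref{rep} gives the known formula $P(t)=e^{-\pi\Delta^2t/2}$ \cite{Leggett}, for every $\beta$. This completes the proof of Theorem \ref{main}(a).

Now let $\beta=\infty$, and move the part $L_2$ of the counterterm into the functional. This gives
$$
P(t)=e^{-\gamma_*t}\sum_{m\ \rm even}g^mp_m(t).
$$
Here $p_m$ is the limit of the entry $\xi=0$ of $Z_m$, for the gas with flips $(S_\pm,\pm1,1)$, with $w_2(1)=0$ and with $\Phi=\exp(-\gamma_*\int(1-\xi^2))$. By (E2) we can take $B=1$ if $\eta\le1/\gamma_*$. Thus $\lambda_0$ does not depend on $\gamma_*$. Using \eqref{scale}, we choose $\Delta$ such that $\gamma_*=2\lambda_0$. Then \eqref{Zb} yields
$$
|p_m(t)|\le C^me^{\gamma_*t/2},
$$
uniformly in $\alpha$. For $\alpha$ close to $1/2$ the number $|g|$ is small, and so $|P(t)|\le Ce^{-\gamma_*t/2}$. This is the decay mentioned in Remark 3.

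The first two terms are $p_0(t)=e^{-\gamma_*t}$ and, for $t\ge1$,
\begin{align*}
p_2(t)={}&2\int_1^t\tau^{-2\alpha}(t-\tau)e^{-\gamma_*(t-\tau)}d\tau\\
&+2\int_0^1\tau^{-2\alpha}\big[(t-\tau)e^{-\gamma_*(t-\tau)}-te^{-\gamma_*t}\big]d\tau .
\end{align*}
The second integral is $O(te^{-\gamma_*t})$. For $\alpha<1/2$ and large $t$ we thus have $p_2(t)\ge c/t$, with $c>0$ uniform in $\alpha$. Since $g^2<0$,
$$
e^{\gamma_*t}P(t)\le e^{-\gamma_*t}-c|g|^2/t+C|g|^4e^{\gamma_*t/2}.
$$
Choose $t$ with $e^{-\gamma_*t}=|g|^3$. The right side becomes $|g|^3-c'|g|^2/\log(1/|g|)+C|g|^{5/2}$, which is negative for small $|g|$. This proves Theorem \ref{main}(b). \qed

\subsection{Proof of Corollary \ref{cor}}

Part (b) was proved in Section \ref{gen}. For (a), take $\beta=2\pi$ by \eqref{scale}. Since the left side is at most $2$, we may assume that $\Delta$ is small.

By \eqref{Rb}, $(G+\lambda_0)^{-1}$ is analytic in $\Delta$ near zero. At $\Delta=0$ we have $G=H_0+\alpha\xi^2$. This operator has the simple eigenvalue $0$, with eigenvector $\psi$, and a gap $\alpha$. By analytic perturbation theory \cite{K}, $G$ has a simple eigenvalue $\gamma_1(\Delta)$ near zero. Both $\gamma_1$ and its weight $\mu(\{\gamma_1\})$ are analytic in $\Delta$. They are even, because $P$ is even in $\Delta$. So \eqref{PG} gives
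\begin{equation}\label{one}
\sup_{t\ge0}|P(t)-e^{-\gamma_1t}|\le C\Delta^2,\qquad \gamma_1=\gamma''\Delta^2+O(\Delta^4).
\end{equation}
By \eqref{FV}, the coefficient of $\Delta^2$ in $P(t)$ is
$$
-\lim_{a\to0}\int_0^t(t-s)\,\Re(a+is)^{-2\alpha}\,e^{-k_{\beta,a}(s)}ds .
$$
By \eqref{one}, it equals $-\gamma''t+O(1)$ as $t\to\infty$. The function $s^{1-2\alpha}e^{-k_{\beta,a}(s)}$ has an integrable majorant, uniformly in $a\le1$. Hence
$$
\gamma''=\lim_{a\to0}\frac12\int_\RR(a+is)^{-2\alpha}e^{-k_{\beta,a}(s)}ds=\frac12\int_\RR\Big(\frac\beta\pi\cosh\frac{\pi s}\beta\Big)^{-2\alpha}ds .
$$
In the last step we moved the contour to ${\rm Im}\,s=-\beta/2$. The right side equals $\Delta^{-2}\tau_{\rm rel}^{-1}$. Thus $\gamma_1\tau_{\rm rel}=1+O(\Delta^2)$, so that $e^{-\gamma_1t}-e^{-t/\tau_{\rm rel}}=O(\Delta^2)$ uniformly in $t$. Together with \eqref{one}, this proves the corollary. \qed

\begin{thebibliography}{99}

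\bibitem{BFS} V. Bach, J. Fr\"ohlich, I.M. Sigal: {\em Return to equilibrium}, J. Math. Phys. {\bf 41}, 3985-4060 (2000)

\bibitem{BLZ} V.V. Bazhanov, S.L. Lukyanov, A.B. Zamolodchikov: {\em Integrable structure of conformal field theory, quantum KdV theory and thermodynamic Bethe ansatz}, Commun. Math. Phys. {\bf 177}, 381-398 (1996)

\bibitem{EGW} R. Egger, H. Grabert, U. Weiss: {\em Crossover from coherent to incoherent dynamics in damped quantum systems}, Phys. Rev. E {\bf 55}, R3809 (1997)

\bibitem{FLS} P. Fendley, F. Lesage, H. Saleur: {\em A unified framework for the Kondo problem and for an impurity in a Luttinger liquid}, J. Stat. Phys. {\bf 85}, 211-249 (1996)

\bibitem{Ga} G. Gallavotti: {\em Renormalization theory and ultraviolet stability for scalar fields via renormalization group methods}, Rev. Mod. Phys. {\bf 57}, 471-562 (1985)

\bibitem{Gr} R.B. Griffiths: {\em Correlations in Ising ferromagnets. I}, J. Math. Phys. {\bf 8}, 478-483 (1967)

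\bibitem{HLV} B. Hinrichs, J. Lampart, J. Valent\'in Mart\'in: {\em Ultraviolet renormalization of spin boson models I. Normal and 2-nilpotent interactions}, arXiv:2502.04876

\bibitem{JP} V. Jak\v si\'c, C.-A. Pillet: {\em On a model for quantum friction. III. Ergodic properties of the spin-boson system}, Commun. Math. Phys. {\bf 178}, 627-651 (1996)

\bibitem{K} T. Kato: Perturbation Theory for Linear Operators, Springer Verlag 1966

\bibitem{Kennes} D.M. Kennes, O. Kashuba, M. Pletyukhov, H. Schoeller, V. Meden: {\em Oscillatory dynamics and non-Markovian memory in dissipative quantum systems}, Phys. Rev. Lett. {\bf 110}, 100405 (2013)

\bibitem{KM} M. K\"onenberg, M. Merkli: {\em On the irreversible dynamics emerging from quantum resonances}, J. Math. Phys. {\bf 57}, 033302 (2016)

\bibitem{KMS} M. K\"onenberg, M. Merkli, H. Song: {\em Ergodicity of the spin-boson model for arbitrary coupling strength}, arXiv:1403.3634

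\bibitem{LRV} H. Lacoin, R. Rhodes, V. Vargas: {\em A probabilistic approach of ultraviolet renormalization in the boundary sine-Gordon model}, Probab. Theory Relat. Fields {\bf 185}, 1-40 (2023)

\bibitem{Leggett} A.J. Leggett, S. Chakravarty, A.T. Dorsey, M.P.A. Fisher, A. Garg, W. Zwerger: {\em Dynamics of the dissipative two-state system}, Rev. Mod. Phys. {\bf 59}, 1-85 (1987)

\bibitem{LS} F. Lesage, H. Saleur: {\em Boundary interactions changing operators and dynamical correlations in quantum impurity problems}, Phys. Rev. Lett. {\bf 80}, 4370 (1998)

\bibitem{Mo} J.S. M{\o}ller: {\em Fully coupled Pauli-Fierz systems at zero and positive temperature}, arXiv:1210.7500

\end{thebibliography}
\end{document}
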